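\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[An improved P\'olya inequality]{An improved P\'olya Inequality for Planar Domains of Finite Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
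\subjclass[2020]{Primary 35P15; Secondary 47A75}

\begin{document}

\begin{abstract}
We consider the Dirichlet Laplace operator on an arbitrary open set $\Omega\subset\R^2$ of finite area with $b$ holes. For every $\alpha<1/2$ we prove that its eigenvalues satisfy $|\Omega|\lambda_k\ge 4\pi k+ck^\alpha-Cb\ln^2(k+1)$, with positive constants that depend on $\alpha$ only. No such estimate holds for $\alpha>1/2$.

It follows that P\'olya's conjecture is true for all planar domains with $b$ holes and all $k\ge k_0(b)$, whatever their shape or regularity. For simply connected domains P\'olya's inequality is improved by a universal second term of almost the correct order.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\Omega\subset\R^2$ be an open set of finite area $|\Omega|$, and let $H=-\Delta$ be the operator in $L^2(\Omega)$ associated with the Dirichlet integral on $H^1_0(\Omega)$. We list its eigenvalues with multiplicity,
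\[
0<\lambda_1\le\lambda_2\le\lambda_3\le\dots,
\]
and write $N(\La)$ for the number of those below $\La$. According to Weyl's law, $|\Omega|\lambda_k\sim4\pi k$. In 1954 P\'olya \cite{Po54} conjectured that
\begin{equation}
\label{in:polya}
|\Omega|\,\lambda_k\ \ge\ 4\pi k
\end{equation}
for all $\Omega$ and all $k$, and in \cite{Po61} he proved this for domains that tile the plane.

For general sets only weaker forms of (\ref{in:polya}) are known. With $x_\pm=\max\{\pm x,0\}$, the results of Berezin \cite{Be72} and of Li and Yau \cite{LY83} state that
\begin{equation}
\label{in:bly}
\Tr(H-\La)_-^\sigma\ \le\ L^{cl}_{\sigma,2}\,|\Omega|\,\La^{\sigma+1},\qquad L^{cl}_{\sigma,2}=\frac1{4\pi(\sigma+1)},
\end{equation}
for $\sigma\ge1$; the conjecture is the case $\sigma=0$. From (\ref{in:bly}) one obtains (\ref{in:polya}) up to a factor $1/2$, and Speciel \cite{Sp26} has raised this factor to $2/3$.

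One expects (\ref{in:polya}) to hold with room to spare. Under the hypotheses of Ivrii's theorem \cite{Iv80},
\begin{equation}
\label{eq:two}
|\Omega|\,\lambda_k=4\pi k+\frac{|\partial\Omega|}{|\Omega|^{1/2}}\sqrt{4\pi k}+o(\sqrt k),\qquad k\to\infty,
\end{equation}
and much work has gone into finding uniform bounds that retain a trace of the second term. Melas \cite{Me03} found a first correction to (\ref{in:bly}). For sums of eigenvalues, and under assumptions on the boundary, Kova\v r\'ik, Vugalter and Weidl \cite{KVW09} came arbitrarily close to the order in (\ref{eq:two}). For $\sigma\ge3/2$ this order was reached on general sets by Weidl \cite{We08} and by Geisinger, Laptev and Weidl \cite{GLW11}, who asked whether the range of $\sigma$ can be extended. We refer to \cite{FL,FLP} for later results on convex and on general sets.

Much less is known for $\sigma=0$. Filonov, Levitin, Polterovich and Sher proved (\ref{in:polya}) for discs and annuli \cite{FLPS23,FLPS26}. Very recently Tang and Wang \cite{TW26} proved it, with strict inequality, for all bounded simply connected domains. They also point out that, by a result of Safarov and Filonov \cite{SF10}, a smooth domain satisfies a two-term bound beyond a threshold depending on the domain, and that sufficiently small holes can then be added. These arguments give neither a uniform second term nor a uniform statement for domains with holes.

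In this paper we obtain both. A \emph{hole} of $\Omega$ is a bounded component of $\R^2\setminus\Omega$. We show that for every $\alpha<1/2$ and every $\Omega$ with at most $b$ holes
\begin{equation}
\label{in:intro}
|\Omega|\,\lambda_k\ \ge\ 4\pi k+c_\alpha k^\alpha-C_\alpha\,b\ln^2(k+1),\qquad k\in\mathbb N .
\end{equation}
Thus, for each number of holes, P\'olya's conjecture holds for all domains at once, apart from finitely many indices $k$. For $b=0$ we also get an improvement of (\ref{in:bly}) for all $\sigma\ge0$.

From \cite{TW26} we take the central idea of a unitary transport along curves that is generated by the unilateral shift. Its curvature is positive, has rank one, and integrates to the Weyl term. In section \ref{sec:chords} we turn this idea into an estimate for quadratic forms, in the spirit of Pr\"ufer's method and of Liv\v sic's inequality for dissipative operators. In this form it tolerates holes, as well as changes of the transport.

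In section \ref{sec:pert} we construct such changes. They show that the estimate, with its sharp constant, persists to first order when one adds certain band-limited potentials.

In section \ref{sec:lower} we prove (\ref{in:intro}). We find $k^\alpha$ places where the essential part of $\Omega$ is touched by a large half-disc from outside. Since band-limited functions are dense on a half-line, at each of these places we can imitate a thin repulsive layer. Such a layer lowers the phase-space volume by a fixed amount, while the eigenfunctions hardly feel it.

We do not settle P\'olya's conjecture for $b\ge1$ and small $k$. The constants in (\ref{in:intro}) are not explicit, and the endpoint $\alpha=1/2$ is left open.

\section{Considerations on horizontal chords}
\label{sec:chords}

We write $z=x+iy$, $\bar\partial=(\partial_x+i\partial_y)/2$, $\partial=(\partial_x-i\partial_y)/2$ and $\jb z=(1+|z|^2)^{1/2}$, and we call $y$ the height of $z$. Scalar products are linear in the second argument. We work at the energy $\La=4$, where the Weyl term is $|\Omega|/\pi$ and
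\[
\int\left(|\bar\partial u|^2-|u|^2\right)=\frac14\int\left(|\nabla u|^2-4|u|^2\right),\qquad u\in H^1_0(\Omega).
\]

A \emph{polygon} is a bounded open set that is the interior of its closure and is bounded by finitely many disjoint simple closed polygonal lines. It is \emph{generic} if its vertices have distinct heights. A \emph{shear} is a map $\Phi(x,y)=(x+h(x,y),y)$ with $h$ smooth and bounded and $|\nabla h|\le1/2$. In this section and the next, $G=\Phi(\Omega)$ is the image of a generic polygon under a shear. A \emph{chord} $I=[x_1,x_2]\times\{y\}$ is a component of the intersection of $\overline G$ with a horizontal line. The symbol $\int\dots dI$ means summation over the chords of height $y$, followed by integration in $y$.

Fix a $k$-dimensional subspace $E\subset C_0^\infty(G)$, equipped with the scalar product of $H^1$, and let $\ell^2=\ell^2(\{1,2,\dots\})$. For a bounded Hermitian form
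\[
\cM[u,\psi]=\jb{u,Du}+2\re\jb{\psi,Bu}+\jb{\psi,A\psi}
\]
on $E\oplus\ell^2$ we put $\cM'=A\psi+Bu$ and $\tr\cM=\Tr A$. The bracket
\[
\{\cM,\mathcal N\}=2\re\jb{i\cM',\mathcal N'}
\]
is antisymmetric, and it is the derivative of $\mathcal N$ along the flow $\dot\psi=i\cM'$.

A \emph{connection} is a pair of such forms $\cC_x,\cC_y$, depending smoothly on $z\in\overline G$, which do not depend on $u$ when $z\in\partial G$. Its curvature is
\[
\cR=\partial_x\cC_y-\partial_y\cC_x+\{\cC_x,\cC_y\},
\]
and we assume that $\cR$ is continuous in the trace norm.

Let $S$ be the forward shift on $\ell^2$ and $e=(1,0,0,\dots)$. With the convention $\psi_0=u(z)$, the \emph{standard connection} is
\[
\cC_x^0=-2\im\sum_{n\ge1}\overline{\psi_n}\psi_{n-1},\qquad
\cC_y^0=-2\re\sum_{n\ge1}\overline{\psi_n}\psi_{n-1}.
\]
Up to normalisation it describes the transport of \cite{TW26}. We have
\[
i(\cC_x^0)'=iA_0\psi-u(z)e,\qquad A_0=i(S-S^*).
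\]
The spectral measure of $A_0$ at $e$ is the semicircle law, so that
\begin{equation}
\label{eq:kernel}
\mathsf k(s):=\jb{e,e^{isA_0}e}=\frac1{2\pi}\int_{-2}^2e^{is\xi}\sqrt{4-\xi^2}\,d\xi .
\end{equation}
The derivations $D_x=\partial_x+\{\cC_x^0,\cdot\}$ and $D_y=\partial_y+\{\cC^0_y,\cdot\}$ act on $\psi_n$, $n\ge1$, by
\begin{equation}
\label{eq:D}
D_x\psi_n=\psi_{n+1}-\psi_{n-1},\qquad D_y\psi_n=-i(\psi_{n+1}+\psi_{n-1}).
\end{equation}
The sum $D_x\sum\overline{\psi_n}\psi_{n-1}$ telescopes to $\overline{\psi_1}\partial_xu-|u|^2-|\psi_1|^2$. Hence
\begin{equation}
\label{eq:R0}
\cR^0=D_x\cC^0_y-\partial_y\cC_x^0=2|r|^2-2\left(|\bar\partial u|^2-|u|^2\right),\qquad r:=\psi_1-\bar\partial u .
\end{equation}

A \emph{boundary term} on the chord $I$ is an expression
\[
\cP_I[\psi]=\jb{\psi(x_1),P_1\psi(x_1)}+\jb{\psi(x_2),P_2\psi(x_2)}
\]
with trace class operators $P_1,P_2\ge0$, and $\tr\cP_I=\Tr P_1+\Tr P_2$. All objects attached to chords are assumed to be piecewise continuous in the height. The basic estimate is

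\begin{lemma}
\label{lem:count}
For each generic polygon $\Omega$ with at most $b$ holes there is a set $Y$ of at most $8b$ heights with the following property. Let $G$ and $E$ be as above, let $0<\delta<1/2$, and let $\cC$ be a connection with $\cC_x=\cC_x^0$ at the heights in $Y$. Suppose that on each chord a boundary term $\cP_I$ and a Hermitian form $q_I$ on $E$ are given such that
\begin{equation}
\label{in:hyp}
\int_I\cR[u,\psi(x)]\,dx+\cP_I[\psi]+q_I[u]\ \ge\ 0
\end{equation}
for all $u\in E$ and all solutions of $d\psi/dx=i\cC_x'$ on $I$. If $\int q_I[u]\,dI\le-\delta\|u\|^2_{H^1}$ on $E$, then
\[
\pi k\ \le\ \frac12\int_G\tr\cR+\frac12\int\tr\cP_I\,dI+4\delta k+Cb\ln^2(k/\delta)
\]
with an absolute constant $C$.
\end{lemma}

\begin{remark}
For $b=0$, $\cC=\cC^0$ and $\cP_I=0$, the lemma and (\ref{eq:R0}) give the non-strict form of the theorem of Tang and Wang.
\end{remark}

The contribution of the holes is controlled by the following fact, which is proved in the appendix.

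\begin{lemma}
\label{lem:hankel}
For each $n\in\mathbb N$, the operator on $L^2(0,\infty)$ with kernel $\mathsf k(s+s')$ is the sum of an operator of rank at most $Cn^2$ and an operator of norm at most $C2^{-n/2}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:count}]
\emph{Step 1. Transport along paths.} A path is composed of horizontal segments in $\overline G$ and arcs of $\partial G$, and it has its ends on $\partial G$. We regard a form $\cM$ as an operator on $E\oplus\ell^2\oplus E$, and we introduce an involution $\Xi$ on this space:
\[
\cM=\begin{pmatrix}D&B^*&0\\B&A&0\\0&0&0\end{pmatrix},\qquad
\Xi=\begin{pmatrix}0&0&-1\\0&1&0\\-1&0&0\end{pmatrix}.
\]
Along a path $\gamma$ we solve $\dot T=i\Xi(\dot x\,\cC_x+\dot y\,\cC_y)T$, starting from the identity. On arcs of $\partial G$ formed by left ends of chords we replace $\cC_y$ by $\cC_y-P_1$, and on arcs formed by right ends by $\cC_y+P_2$. Since $T^*\Xi T=\Xi$, the final value has the form
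\begin{equation}
\label{eq:T}
T_\gamma=\begin{pmatrix}1&0&0\\w&\tau&0\\K_\gamma&w^*\tau&1\end{pmatrix},\qquad \tau\text{ unitary},\qquad K_\gamma+K_\gamma^*=w^*w .
\end{equation}
For a path in $\partial G$ we have $w=0$ and $K_\gamma=0$. Therefore $K_\gamma$ does not change when boundary arcs are removed from the ends of $\gamma$. Nor does it change when we insert a segment that is run through forth and back.

We shall sweep $G$ by finitely many moving paths and follow the matrix
\[
F=\delta^2-\frac{i\delta}2+\sum_\gamma K_\gamma-i\int_{\text{swept chords}}q_I\,dI .
\]
By (\ref{eq:T}), $\re F\ge\delta^2+w^*w/2$ for each of the paths. Let $\Theta$ be the sum of the arguments of the eigenvalues of $F$, taken in $(-\pi/2,\pi/2)$. This is a continuous branch of $\arg\det F$. There are no paths at the beginning and at the end of the sweep. So $\Theta\le-k(\pi/2-2\delta)$ at the beginning and $\Theta\ge k(\pi/2-2\delta)$ at the end. It remains to bound the increase of $\Theta$.

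\emph{Step 2. Sweeping a trapezoid.} The chords through the vertices divide $G$ into trapezoids, possibly with curved lateral sides or with a horizontal side reduced to a point. Suppose that a path contains a horizontal side of a trapezoid and has this trapezoid on its right. We replace that side by a piece of one lateral side, a chord $I$, and a piece of the other lateral side, and we move $I$ across the trapezoid at unit vertical speed.

Let $T(x)$ be the transport from the initial point of the path to $(x,y)\in I$. We use $T^{-1}\Xi=\Xi T^*$ and
\[
\frac d{dx}\,T^*\cC_yT=T^*\left(\partial_x\cC_y+\{\cC_x,\cC_y\}\right)T .
\]
For upward and for downward motion, Duhamel's formula gives $\dot T_\gamma=iT_\gamma\Xi\cM$ with
\[
\cM=\Big[T^*\cC_yT\Big]_{x_1}^{x_2}-\int_IT^*(\partial_y\cC_x)T\,dx+\cP_I=\int_IT^*\cR T\,dx+\cP_I .
\]
Here $\cP_I$ is expressed through the initial data. For $u=0$ the transport is unitary, hence $\tr\cM=\int_I\tr\cR\,dx+\tr\cP_I$.

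By (\ref{in:hyp}) we can write $\cM+q_I=\sum_n|\jb{\phi_n,\psi}+l_nu|^2$, with linear functionals $l_n$ on $E$ and $\sum\|\phi_n\|^2=\tr\cM$. From the lower left entry of $\dot T_\gamma$ we read off
\[
\dot F=i\sum_n(w^*\tau\phi_n-l_n^*)\,l_n .
\]
With $a_n=(F^*)^{-1}l_n^*\in E$ it follows that
\begin{align*}
\dot\Theta=\im\Tr F^{-1}\dot F&=\sum_n\left(\re\jb{wa_n,\tau\phi_n}-\re\jb{a_n,Fa_n}\right)\\
&\le\sum_n\left(\|wa_n\|\,\|\phi_n\|-\tfrac12\|wa_n\|^2\right)\ \le\ \tfrac12\tr\cM .
\end{align*}
If each trapezoid is swept once, these contributions add up to the first two terms in the assertion.

\emph{Step 3. Forks.} A \emph{fork} is a chord $I$ with a vertex in its interior. This vertex divides it into two segments $I'$ and $I''$. One trapezoid, the wide one, has the side $I$. On the other side of the fork two narrow trapezoids have the sides $I'$ and $I''$.

Suppose that $\cC_x=\cC_x^0$ on a fork, and replace the path $I$ by the two paths $I',I''$, or conversely. By (\ref{eq:T}), $F$ changes by the matrix $X$ of the sesquilinear form
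\[
\pm\int_{I''}\int_{I'}\overline{u_1(x'',y)}\,\mathsf k(|x''-x'|)\,u_2(x',y)\,dx'dx'' .
\]
We have $\|u(\cdot,y)\|_{L^2(\R)}\le\|u\|_{H^1}$. So Lemma \ref{lem:hankel} gives $X=X_1+X_2$, where $\|X_2\|\le\delta^2/(2k)$ and $X_1$ has rank $\varrho\le C\ln^2(k/\delta)$. Adding $X_2$ changes $\Theta$ by at most $1$. For $0\le s\le1$ the matrix $F+X_2+sX_1$ has positive real part, and its determinant is a polynomial in $s$ of degree at most $\varrho$. So adding $X_1$ changes $\Theta$ by at most $\pi\varrho$.

It now suffices to organise the sweep so that paths are split or joined at no more than $8b$ forks, whose heights depend only on $\Omega$. These heights form the set $Y$.

\emph{Step 4. The order of the sweep.} The trapezoids are the edges of a graph whose nodes are the chords through the vertices. The forks have degree three and the other nodes have degree one or two. The graph and the heights of its nodes do not depend on $\Phi$. It is homotopy equivalent to $\overline\Omega$, so it has at most $b$ independent cycles. We may treat its components separately, and we assume that it is connected and has exactly $b$ independent cycles.

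To cut the graph at a fork means to separate its three edges. Each of the resulting loose ends is an \emph{entrance} if its trapezoid lies above the fork, and an \emph{exit} otherwise. If $b=0$ we make no cuts. If $b\ge1$, let the \emph{core} be the graph that remains after repeated removal of leaves. For $b\ge2$ it consists of $2b-2$ branching nodes joined by $3b-3$ chains, and for $b=1$ it is a cycle. An inner node of a chain, or a node of this cycle, is a \emph{turn} if the height along the core has a local extremum there. A turn is a fork whose narrow edges lie in the core and whose wide edge leads into a tree.

For $b=1$ we cut at two consecutive turns. For $b\ge2$ we cut at all branching nodes. In addition, on each chain that has turns we cut at the first turn and, if the number of turns is even, also at the second. These are at most $8b$ cuts.

Every resulting piece is a tree. Each segment of the core retains an even number of turns, so the piece containing it has one entrance and one exit. The other pieces have at most one loose end. Say that a piece precedes another if its exit and the entrance of the other lie on the same fork. This relation has no cycles. Indeed, at a turn the two loose ends of the core are of the same kind. A cycle would therefore consist of whole chains without turns, and the height would increase strictly along it.

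We sweep the pieces in an order compatible with this relation. We start from the entrance, run through from right to left, or from a constant path at a leaf if there is no entrance. We then apply Step 2 to one edge of the tree after the other. If we reach an uncut fork through the wide trapezoid, the path contains $I'$ and $I''$, and both narrow trapezoids lie on its right. If we reach it through the narrow trapezoid at $I'$, we insert $I''$ forth and back at the vertex. The path then contains sides of the other two trapezoids and has both on its right.

When the piece has been swept, the path consists of boundary arcs and of the exit, if there is one, run through from right to left. We remove the boundary arcs. As soon as the exits on a cut fork have been reached, Step 3 turns them into the entrances on that fork. This completes the sweep.
\end{proof}

\section{Results for perturbed forms}
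\label{sec:pert}

For a smooth function $f$ on the unit circle and $n\in\mathbb Z$ put
\[
f_n(z)=\int_{|\zeta|=1}f(\zeta)\,\bar\zeta^{\,n}e^{2i\im(\bar\zeta z)}\,|d\zeta| .
\]
Then $\partial f_n=f_{n+1}$ and $\bar\partial f_n=-f_{n-1}$. We use pairs $(f,g)$ of two kinds. In a pair of the first kind, $f$ is supported in the open fourth quadrant and $g$ in the open first quadrant. In a pair of the second kind, $f$ is supported in the open third quadrant and $g$ in the open second quadrant. We call a function $\chi$ \emph{admissible} if there are finitely many such pairs with
\[
\chi=\sum\re f_1\overline{g_1}\qquad\text{and}\qquad\sum f_0\overline{g_0}=0 .
\]
We shall see that $\chi$ is then a Schwartz function.

For an integer $p\ge2$ and $L\ge1$ let
\[
W(x,y)=\left(1+L^{-2}x^2+L^{-4}y^2\right)^{-p}.
\]
Given $R\ge1$, let $\eta=\eta(y)$ be a smooth function supported in $|y|<R$, with $0\le\eta\le1$, $|\eta'|\le4/R$, and $\eta=1$ for $|y|\le R/2$. We will work near points $z_j=x_j+iy_j$. \emph{In every term that carries the index $j$, the functions $\chi,W,\eta$ and their relatives are taken in coordinates centred at $z_j$.}

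\begin{theorem}
\label{thm:pert}
Let $\chi$ be admissible. There are constants $C_1=C_1(p)\ge1$, and $C_*,\eps_*>0$ depending on $p,L,\chi$, such that the following holds. Let $\Omega$, $G$, $Y$, $\delta$ be as in Lemma \ref{lem:count}, and let $0<\eps\le\eps_*$ and $R\ge1/\eps$. Assume that the strips $|y-y_j|<R$, $j=1,\dots,m$, are disjoint and contain no height from $Y$. For $\kappa_j\in[0,1]$ put
\begin{align*}
Q[u]=\int_G\left(|\bar\partial u|^2-|u|^2\right)&+\eps\sum_j\int_G\eta\left(-\chi|u|^2+\kappa_jW\left(C_1|\partial_xu|^2-|u|^2\right)\right)\\
&+C_*\eps^2\sum_j\int_GW\left(|u|^2+|\nabla u|^2\right).
\end{align*}
If $Q[u]\le-\delta\|u\|^2_{H^1}$ on a $k$-dimensional subspace of $H^1_0(G)$, then
\[
\pi k\ \le\ |G|+\eps\sum_j\int_G\eta\left(\chi+C_1\kappa_jW\right)+C_*\eps^2m+4\delta k+Cb\ln^2(k/\delta).
\]
\end{theorem}

\begin{remark}
The potential $\chi$ may have either sign, and it enters the bound with the semi-classical coefficient. The terms with $\kappa_j$ are not sharp. They will be used to absorb errors.
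\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
By approximation there is a $k$-dimensional space $E\subset C_0^\infty(G)$ on which $2Q[u]\le-\delta\|u\|^2_{H^1}$. We apply Lemma \ref{lem:count}, where $q_I$ is twice the integral over $I$ of the integrand of $Q$. Outside the strips we take $\cC=\cC^0$ and $\cP_I=0$, and there (\ref{in:hyp}) follows from (\ref{eq:R0}). It is thus enough to consider one strip, with $z_j=0$ and $\kappa_j=\kappa$. Below, $C_*$ denotes varying constants that depend on $p,L,\chi$.

\emph{Step 1. The connection.} Let $\omega_f=\sum_{n\ge1}f_n(z)\psi_n$. This is an analogue of the potential in the Moutard transformation: by (\ref{eq:D}),
\begin{equation}
\label{eq:omega}
\begin{gathered}
D_x\omega_f=-f_1u-f_0\psi_1,\qquad D_y\omega_f=-if_1u+if_0\psi_1,\\
(D_xD_y-D_yD_x)\,\omega_f=2if_1r .
\end{gathered}
\end{equation}
Fix a smooth function $\theta(y)$ that equals $0$ for $y\le-1$ and $1$ for $y\ge1$. Summing over the pairs that define $\chi$, we set
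\begin{align*}
\cJ_x&=\sum\im\left(\theta\,\overline{\omega_g}\,D_x\omega_f-(1-\theta)\,\omega_fD_x\overline{\omega_g}\right),\\
\cJ_y&=\sum\im\left(\theta\,\overline{\omega_g}\,D_y\omega_f-(1-\theta)\,\omega_fD_y\overline{\omega_g}+\theta'\omega_f\overline{\omega_g}\right).
\end{align*}
In $D_x\cJ_y-D_y\cJ_x$ the terms with $\theta'$ cancel. Moreover, (\ref{eq:omega}) gives
\[
D_x\omega_fD_y\overline{\omega_g}-D_y\omega_fD_x\overline{\omega_g}=-2i\left(f_1\overline{g_1}|u|^2-f_0\overline{g_0}|\psi_1|^2\right).
\]
Since $\sum f_0\overline{g_0}=0$, we find
\begin{equation}
\label{eq:dJ}
\begin{gathered}
D_x\cJ_y-D_y\cJ_x=2\re(\bar l\,r)+2\chi|u|^2,\\
l=\sum\left(\theta\,\overline{f_1}\,\omega_g+(1-\theta)\,\overline{g_1}\,\omega_f\right).
\end{gathered}
\end{equation}
The trace of the form $\re(\bar l\,r)$ is the real part of the coefficient of $\psi_1$ in $l$, and this is $\chi$. We take $\cC=\cC^0+\eps\eta\cJ$. Its curvature is
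\begin{equation}
\label{eq:Reps}
\cR=\cR^0+\eps\eta\,(D_x\cJ_y-D_y\cJ_x)-\eps\eta'\cJ_x+\eps^2\eta^2\{\cJ_x,\cJ_y\}.
\end{equation}

\emph{Step 2. Decay.} The quantity $|f|_z=(\sum_{n\ge0}|f_n(z)|^2)^{1/2}$ is bounded, by Parseval's identity. The phase in the integral for $f_n$ has the angular derivative $-n-2\re(\bar\zeta z)$. We integrate by parts. If $\re(\bar\zeta z)\ge c|z|$ for all $\zeta\in\operatorname{supp}f$ and all $z$ in some cone, then $|f|_z$ decays faster than any power of $|z|$ within distance $1$ of this cone. Within distance $1$ of the opposite cone the same holds for each fixed $f_n$. In particular, $\chi$ is a Schwartz function.

Consider a pair of the first kind, and let $z'$ lie to the right of $z$ at the same height. For $\iota=0,1$ and every $N$ we claim that
\begin{equation}
\label{in:decay}
|\theta f_\iota(z)|\,|g|_{z'}+|(1-\theta)g_\iota(z)|\,|f|_{z'}\ \le\ C_N\jb z^{-N}\jb{z'}^{-N}.
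\end{equation}
The first term vanishes unless $y\ge-1$. If $x\ge0$, then $|z'|\ge|z|$ and $z'$ is near the first quadrant, where $|g|_{z'}$ decays rapidly. If $x\le0$, then $z$ is near the second quadrant, where $f_\iota$ decays rapidly. In this case we also use $|g|_{z'}\le C_N\jb z^N\jb{z'}^{-N}$, which holds because $z'$ lies in a narrow cone around the positive axis once $|z'|\ge C|z|$. The second term is treated in the same way, with the fourth and third quadrants. For a pair of the second kind, (\ref{in:decay}) holds with $z'$ to the left of $z$.

Put $\nu=2p+2$. Let $\mathcal L$ be the finite set of the functionals
\[
\jb z^{\nu}\theta\,\overline{f_\iota}\,\omega_g,\qquad\jb z^\nu(1-\theta)\,\overline{g_\iota}\,\omega_f,\qquad\jb z^{-\nu}\omega_f,\qquad\jb z^{-\nu}\omega_g ,
\]
formed with all the pairs, and define
\[
\cE=\sum_{\mathsf l\in\mathcal L}|\mathsf l|^2+\jb z^{-2p}\left(|u|^2+|\psi_1|^2\right).
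\]
Each $\mathsf l\in\mathcal L$ has the form $c(z)\omega_f$, where $f$ now stands for either member of a pair, and
\begin{equation}
\label{in:loc}
|c(z)|\,|f|_{z'}\le C_*\jb z^{-p-1}\jb{z'}^{-p-1}
\end{equation}
for all $z'$ on the horizontal half-line from $z$ that belongs to the kind of the pair. Hence $\tr\cE\le C_*W$. From (\ref{eq:omega}), and from (\ref{in:decay}) with $z'=z$, we obtain
\[
|l|^2+|\cJ_x|\le C_*\cE,\qquad\|\cJ_x'\|^2\le C_*\jb z^{-2\nu}\cE,\qquad\|\cJ_y'\|^2\le C_*\jb z^{2\nu}\cE .
\]
As $|\eta'|\le4\eps$, the last two terms in (\ref{eq:Reps}) are bounded in modulus by $C_*\eps^2\cE$. Together with (\ref{eq:R0}) and (\ref{eq:dJ}) this yields
\begin{align}
\label{in:Rlow}
\tfrac12\cR&\ \ge\ \tfrac12|r|^2-|\bar\partial u|^2+(1+\eps\eta\chi)|u|^2-C_*\eps^2\cE,\\
\label{in:Rtr}
\tfrac12\tr\cR&\ \le\ 1+\eps\eta\chi+C_*\eps^2W .
\end{align}

\emph{Step 3. Two estimates on a chord.} Let $\psi$ solve
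\[
d\psi/dx=i\cC_x'=iA_0\psi-u\,e+i\eps\eta\cJ_x'
\]
on $I$. Then $|d\omega_f/dx|\le C_*|f|_z(|u|+|\psi_1|+\eps\cE^{1/2})$. Given $\mathsf l=c\,\omega_f\in\mathcal L$, we integrate this inequality from the end $z_*$ of $I$ that lies on the half-line in (\ref{in:loc}). By the Cauchy--Schwarz inequality,
\[
|\mathsf l(z)|^2\le2|c(z)|^2|\omega_f(z_*)|^2+C_*\jb z^{-2p-2}\int_I\left(W(|u|^2+|\psi_1|^2)+\eps^2\cE\right)dx' .
\]
We sum over $\mathcal L$ and integrate over $I$. For small $\eps$ the last term can be absorbed, and we get a boundary term $\cP_I^{(1)}$ with
\begin{equation}
\label{in:E}
\int_I\cE\le\cP^{(1)}_I+C_*\int_IW\left(|u|^2+|\nabla u|^2+|r|^2\right),\qquad\tr\cP_I^{(1)}\le C_*\int_IW .
\end{equation}

Next fix a Schwartz function $\mathsf m$ on $\R$ with integral $1$ whose Fourier transform is supported in $[-1,1]$. By (\ref{eq:kernel}) there is $\phi\in\ell^2$ with $\mathsf m(s)=\jb{\phi,e^{isA_0}e}$. Let $u_I$ be the restriction of $u$ to $I$, extended by zero. Integrating the derivative of $x'\mapsto\jb{\phi,e^{i(x-x')A_0}\psi(x')}$ over $I$, we find
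\[
|\mathsf m*u_I(x)|\le\sum_{\iota=1,2}\left|\jb{\phi,e^{i(x-x_\iota)A_0}\psi(x_\iota)}\right|+C_*\eps\Big(\int_I\cE\Big)^{1/2}.
\]
The difference $u_I-\mathsf m*u_I$ is the convolution of $u_I'$ with a fixed, rapidly decaying function. Since $W(x,y)\le C_p\jb{x-x'}^{2p}W(x',y)$, it follows that
\begin{equation}
\label{in:low}
\begin{gathered}
\int_IW|u|^2\le\cP_I^{(2)}+C_1\int_IW|\partial_xu|^2+C_*\eps^2\int_I\cE,\\
\tr\cP_I^{(2)}\le C_1\int_IW,
\end{gathered}
\end{equation}
where $C_1$ depends on $p$ only.

We integrate (\ref{in:Rlow}) over $I$, add $\eps\eta\kappa$ times (\ref{in:low}), and insert (\ref{in:E}). For small $\eps$ the term $|r|^2/2$ absorbs $C_*\eps^2W|r|^2$. This proves (\ref{in:hyp}) with
\[
\cP_I=2\eps\eta\kappa\,\cP_I^{(2)}+C_*\eps^2\,\cP_I^{(1)} .
\]
The assertion now follows from Lemma \ref{lem:count} and (\ref{in:Rtr}).
\end{proof}

The Fourier transform of an admissible function has compact support, away from the origin. Nevertheless such functions can imitate a thin layer, if large errors are allowed on its left. The proof of this is given in the appendix.

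\begin{lemma}
\label{lem:approx}
There is a Schwartz function $\beta_2\ge0$ on $\R$, with $\beta_2\ge1$ on $[-1,1]$, that has the following property. Let $\beta(x,y)=\beta_1(x)\beta_2(y)$ with a real function $\beta_1\in C_0^\infty(\R)$, and let $\vartheta>0$. Then there is an admissible $\chi$ such that $\varsigma=\chi+\beta$ satisfies
\[
|\varsigma(x,y)|+\Big|\int_x^\infty\partial_y\varsigma(x',y)\,dx'\Big|\ \le\ \vartheta\,e^{x_-}\,W(x_+,y)\qquad\text{on }\R^2 .
\]
\end{lemma}

\section{Lower bounds on individual eigenvalues}
\label{sec:lower}

We can now state the main result.

\begin{theorem}
\label{thm:main}
For every $0<\alpha<1/2$ there are constants $c_\alpha,C_\alpha>0$ such that
\[
|\Omega|\,\lambda_k(\Omega)\ \ge\ 4\pi k+c_\alpha k^\alpha-C_\alpha\,b\ln^2(k+1)
\]
for all $k\in\mathbb N$ and all open sets $\Omega\subset\R^2$ of finite area with at most $b$ holes.
\end{theorem}

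\begin{corollary}
\label{cor:polya}
\textnormal{(a)} For every $s>2$ there is a constant $C_s$ such that P\'olya's inequality $|\Omega|\lambda_k>4\pi k$ holds for all open sets $\Omega\subset\R^2$ of finite area with at most $b$ holes and all $k\ge C_sb^s$.

\textnormal{(b)} If $\Omega$ has no holes, then for $0<\alpha<1/2$, all $\sigma\ge0$ and all $\La>0$
\[
\Tr(H-\La)_-^\sigma\ \le\ \frac{L^{cl}_{\sigma,2}\,|\Omega|\,\La^{\sigma+1}}{1+c'_\alpha\,(|\Omega|\La)^{\alpha-1}},
\]
where $c_\alpha'>0$ depends on $\alpha$ only.
\end{corollary}

\begin{proof}
For (a) choose $\alpha>1/s$. For (b) let $\mu\le\La$. The theorem gives $4\pi N(\mu)+c_\alpha N(\mu)^\alpha\le|\Omega|\mu$, and in particular $N(\mu)\le|\Omega|\La$. Therefore
\[
N(\mu)\left(4\pi+c_\alpha(|\Omega|\La)^{\alpha-1}\right)\le|\Omega|\mu .
\]
This contains the case $\sigma=0$. For $\sigma>0$ we integrate against $\sigma(\La-\mu)^{\sigma-1}d\mu$.
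\end{proof}

\begin{remark}
Let $\mu_k(b)$ be the infimum of $|\Omega|\lambda_k(\Omega)$ over all sets with at most $b$ holes. A square shows that $\mu_k(b)\le4\pi k+C\sqrt k$. So for each fixed $b$ the theorem determines the exponent of the second term:
\[
\mu_k(b)=4\pi k+k^{1/2+o(1)},\qquad k\to\infty .
\]
\end{remark}

\subsection{The essential part of a polygon}

Let $\Omega$ be a polygon and let $v=(H+1)^{-1}1$, extended by zero. This function is continuous, $0\le v\le1$, and $-\Delta v\le1$ on $\R^2$ in the sense of distributions. For $0<t\le1/14$ we put
\[
\cA=\{z\,:\,v(z)\ge t\}.
\]
The first estimate below is of Agmon's type \cite{Ag82}, with $1/v$ acting as an effective potential as in \cite{ADFJM19}.

\begin{lemma}
\label{lem:torsion}
Let $u$ belong to the domain of $H$. If $0\le\lambda\le4$ and if $V>0$ is a bounded Lipschitz function with $|\nabla V|\le2V$, then
\begin{equation}
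\label{in:agmon}
\int V\left(|u|^2+|\nabla u|^2\right)\le C\int_\cA V|u|^2+C\int V|(H-\lambda)u|^2 .
\end{equation}
Moreover,
\begin{equation}
\label{in:point}
|u(z)|^2\le C\sqrt{v(z)}\int e^{-|z-z'|}\,|(H+1)u(z')|^2\,dz' .
\end{equation}
The constants are absolute.
\end{lemma}

\begin{proof}
Since $(-\Delta+1)v=1$ in $\Omega$, the ground state representation gives
\begin{equation}
\label{in:hardy}
\int_\Omega|\varphi|^2/v\ \le\ \|\nabla\varphi\|^2+\|\varphi\|^2,\qquad\varphi\in H_0^1(\Omega).
\end{equation}
For $\varphi=\sqrt Vu$ we have
\[
\|\nabla\varphi\|^2=\re\jb{Vu,Hu}+\int|\nabla\sqrt V|^2|u|^2\le6\|\varphi\|^2+\int V|(H-\lambda)u|^2 .
\]
By (\ref{in:hardy}), $\|\varphi\|^2\le\int_\cA|\varphi|^2+t(\|\nabla\varphi\|^2+\|\varphi\|^2)$. As $7t\le1/2$, these two inequalities imply (\ref{in:agmon}).

The kernel $\Gamma$ of $(H+1)^{-1}$ is non-negative, it is bounded by the free kernel $\Gamma_0$, and $\int\Gamma(z,z')dz'=v(z)$. Hence
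\[
\int\Gamma^2e^{|z-z'|}dz'\le\sqrt{v(z)}\,\Big(\int\Gamma_0^3\,e^{2|z-z'|}dz'\Big)^{1/2}=C\sqrt{v(z)},
\]
and (\ref{in:point}) follows from the Cauchy--Schwarz inequality.
\end{proof}

Next we look for places where $\cA$ is exposed from the left. The direction is chosen by the averaging argument from Kaufman's proof of the projection theorem \cite{Ka68}.

\begin{lemma}
\label{lem:points}
Assume that $\lambda_k\le4$ and $R\ge C(t)\ln(k+1)$. After a rotation, $\Omega$ is generic and there are points $z_1,\dots,z_{m_0}$ with
\[
\max\{1,c\sqrt k\,R^{-6}\}\le m_0\le k,
\]
whose heights differ by more than $2R$, such that in coordinates centred at any of them
\begin{gather}
\label{eq:box}
\cA\cap\left([-3R,0]\times[-3R,3R]\right)=\emptyset,\\
\label{in:layer}
v\le10t\quad\text{on }[-t,3t]\times[-R,R],\qquad\left|\Omega\cap\left([0,2t]\times[-t,t]\right)\right|\ge\pi t^2/8 .
\end{gather}
\end{lemma}

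\begin{proof}
By (\ref{in:hardy}), each of the first $k$ normalised eigenfunctions $u_i$ has at least half of its mass in $\cA$. Comparison with the free heat kernel at time $1$ gives $\sum_{i\le k}|u_i|^2\le e^4/(4\pi)$. So $|\cA|\ge ck$, and the projection of $\cA$ onto one of the axes has measure at least $c\sqrt k$. Hence there are $M=\lceil c\sqrt kR^{-4}\rceil\le k$ parallel lines that meet $\cA$ and have mutual distances at least $4R^4$. We number them consecutively.

Move the centre of a disc of radius $R^4$ along the $i$-th line, coming from infinity, until the disc first touches the compact set $\cA$. Let $p_i$ be a point of contact and $n_i$ the outer normal of the disc at $p_i$. Then $|p_i-p_j|\ge2R^4|i-j|$. Some arc of the unit circle of length $R^{-2}$ contains at least $M/(7R^2)$ of the $n_i$, and we keep only these points.

Choose the direction of the $x$-axis uniformly at random in this arc. The probability that the heights of $p_i$ and $p_j$ differ by at most $2R$ does not exceed $C/(R|i-j|)$. For each $i$ the sum of these probabilities is at most $C\ln(k+1)/R\le1/4$. So, with positive probability, at least half of the points have no other point within height $2R$. We keep these points, and we fix such a direction for which $\Omega$ is generic.

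Put $z_i=p_i-t$. If $p_i+d$ belongs to the rectangle in (\ref{eq:box}), then $d\cdot n_i\le-t/2+3/R$ and $|d|\le5R$. Thus $2R^4\,d\cdot n_i+|d|^2<0$, which means that $p_i+d$ lies in the open disc. This proves (\ref{eq:box}).

For $|y_0|\le R$ we compare $v$ with $t+3x-2x^2+(y-y_0)^2$ on $(0,1)\times(y_0-1,y_0+1)$. The maximum principle gives $v(x,y_0)\le t+3x$, and the first part of (\ref{in:layer}) follows. On the disc $B$ of radius $t$ around $p_i$ we have $v\le7t$. The mean value inequality gives
\[
t\le v(p_i)\le7t\,|\Omega\cap B|/|B|+t^2/8,
\]
which implies the second part.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix an integer $p$ with $1/2-12/p\ge\alpha$. We shall choose $L$, $t$, $\chi$, $\eps$, $\delta_0$, $R_0$ in this order, depending only on $p$, and we put
\[
\delta=\delta_0/k,\qquad R=R_0\,k^{2/p},\qquad\text{with }R_0\ge\eps^{-2}.
\]
Constants $C_p$ depend only on $p$. Constants $C_*$ may also depend on $L,t,\chi$.

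\emph{Step 1. Reduction to an almost optimal polygon.} The infimum $\mu_k(b)$ can be computed over polygons. Indeed, given $\Omega$, we approximate the span of its first $k$ eigenfunctions by a subspace of $C_0^\infty(\Omega)$ and enclose the supports in a polygon whose closure lies in $\Omega$. We fill those holes of the polygon that are contained in $\Omega$. Each remaining hole contains a hole of $\Omega$, so there are at most $b$ of them.

We may therefore fix a polygon $\Omega$ with at most $b$ holes such that
\begin{equation}
\label{in:almost}
|\Omega|\lambda_k\le\mu_k(b)+\delta,\qquad\lambda_k=4(1-\delta).
\end{equation}
Note that $|\Omega|\le Ck$. On the span $E$ of the first $k$ eigenfunctions we have $\|u\|^2_{H^1}\le5\|u\|^2$ and
\begin{equation}
\label{in:neg}
\tfrac14\jb{u,(H-4)u}\ \le\ -\tfrac\delta2\|u\|^2-\tfrac1{32}\|(H-4)u\|^2 .
\end{equation}
We apply Lemma \ref{lem:points} and discard those points whose strips $|y-y_j|<R$ contain a height from $Y$. There remain $m\ge m_0-8b$ points.

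Let $Z_j=[-2R,-R]\times[-R,R]$. We claim that
\begin{equation}
\label{in:dust}
|\Omega\cap Z_j|\le1 .
\end{equation}
Apply (\ref{in:agmon}) to each of the first $k$ eigenfunctions, with $V=e^{-\operatorname{dist}(\cdot,Z_j)}$. By (\ref{eq:box}), the integral of $|u|^2+|\nabla u|^2$ over the unit neighbourhood of $Z_j$ is at most $Cke^{-R}\|u\|^2$ for $u\in E$. A cut-off then gives $\lambda_k(\Omega\setminus Z_j)\le\lambda_k+Cke^{-R}$.

The large rectangle $Z_j$ is not contained in $\Omega$, by (\ref{in:hardy}) and (\ref{eq:box}). So $\Omega\setminus Z_j$ has at most $b$ holes, and (\ref{in:almost}) implies $\lambda_k|\Omega\cap Z_j|\le\delta+Ck^2e^{-R}$. This is (\ref{in:dust}) for large $R_0$.

\emph{Step 2. The layers.} Let $\beta=\beta_1\beta_2$ be as in Lemma \ref{lem:approx}, where $0\le\beta_1\le1$ is supported in $[-t,3t]$ and equals $1$ on $[0,2t]$. In coordinates centred at $z_j$ put
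\[
a_j=\int_\Omega\beta,\qquad\kappa_j=a_j\Big(6C_1\int_{\R^2}W\Big)^{-1}.
\]
By (\ref{in:layer}), $\pi t^2/8\le a_j\le Ct$. H\"older's inequality yields
\[
\int_\Omega\beta\,W^{-1}\le a_j^{7/8}\Big(\int_{\R^2}\beta\,W^{-8}\Big)^{1/8}\le C_p\,t^{-1/4}a_j .
\]
We combine this with (\ref{in:point}), (\ref{in:layer}) and $e^{-|z-z'|}\le C_pW(z')/W(z)$, and obtain
\begin{equation}
\label{in:bump}
\int\eta\beta|u|^2\le C_pt^{1/4}a_j\int W|(H+1)u|^2\le\frac{\kappa_j}4\int W\left(|u|^2+|(H-4)u|^2\right).
\end{equation}
The last inequality, and $\kappa_j\le1$, hold once $t$ is small in terms of $p$ and $L$. This fixes $t$.

The numbers $\kappa_j$ have a lower bound $\kappa_0(p,L,t)>0$. We take $\chi$ and $\varsigma=\chi+\beta$ from Lemma \ref{lem:approx} with $\vartheta=\kappa_0/L$. Since $\varsigma$ is a Schwartz function, the bound in that lemma remains true with $e^{x_-}$ replaced by $e^{\min\{x_-,D\}}$, for some constant $0\le D\le C_*$. Define
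\[
W_*(x,y)=\exp\left(\min\{x_-,\,D,\,D+2R-x_-\}\right)W(x_+,y).
\]
For large $L$ we have $|\nabla W_*|\le2W_*$. By (\ref{eq:box}), $W_*\le W+C_*R^{-p}$ on $\cA$. So (\ref{in:agmon}) gives
\begin{equation}
\label{in:star}
\int W_*\left(|u|^2+|\nabla u|^2\right)\le C\int W|u|^2+C\int W_*|(H-4)u|^2+C_*R^{-p}\|u\|^2 .
\end{equation}

\emph{Step 3. The shear.} We deform $\Omega$ as in the proof of Rellich's identity \cite{Re40}. This will cancel the terms $|\partial_xu|^2$ in $Q$, as well as the contribution of $\varsigma$ to the phase-space volume.

Let $\tilde\eta(x)$ increase smoothly from $0$ to $1$ on $[-2R,-R]$, with $\tilde\eta'\le2/R$, and be constant on either side of this interval. Put
\[
h_j=-\eta(y)\,\tilde\eta(x)\int_x^\infty\left(2C_1\kappa_jW-\varsigma\right)(x',y)\,dx' .
\]
These functions have disjoint supports, and $|h_j|+|\nabla h_j|\le C_*$. Hence $\Phi(x,y)=(x+\eps\sum_jh_j,\,y)$ is a shear for small $\eps$. Let $G=\Phi(\Omega)$ and $\tilde u=u\circ\Phi^{-1}$.

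We call a function \emph{small} if its modulus is bounded by
\[
\left(C_p\kappa_j/L+C_*\eps\right)W_*+C_*R^{-p}.
\]
The following functions are small:
\begin{equation}
\label{eq:small}
\varsigma,\quad\eps W,\quad\kappa_j|\nabla W|,\quad(1-\eta)W,\quad\partial_xh_j-2C_1\kappa_j\eta W,\quad\partial_yh_j .
\end{equation}
This follows from the choice of $\chi$ and from the elementary bounds
\[
W\le W_*+C_*R^{-p},\qquad|\nabla W|\le\frac{C_p}LW,\qquad\int_x^\infty|\partial_yW|\,dx'\le\frac{C_p}L\,W(x_+,y).
\]
As for the derivatives of the cut-offs, the term with $\eta'$ is $O(R^{-2p})$. The term with $\tilde\eta'$ is supported in $Z_j$ and is bounded by $C_*R^{-1}\jb y\,W(0,y)$. This is at most $C_*\eps W_*$ for $|y|\le\sqrt R$, and at most $C_*R^{-p}$ otherwise.

\emph{Step 4. The quadratic form.} Let $u\in E$, and write $u_x,u_y$ for its derivatives. We change variables in $Q[\tilde u]$ and expand in $\eps$. Composition with $\Phi$ changes $\chi$ and $W$ by at most $C_*\eps W$. We obtain
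\[
Q[\tilde u]\ \le\ \tfrac14\jb{u,(H-4)u}+\eps\sum_jQ_j[u],
\]
where
\begin{align*}
Q_j[u]=\int_\Omega\Big(&\tfrac14\partial_xh_j\left(|\nabla u|^2-4|u|^2\right)-\tfrac12\partial_xh_j|u_x|^2-\tfrac12\partial_yh_j\re(\overline{u_x}u_y)\\
&+\eta(\beta-\varsigma)|u|^2+\kappa_j\eta W\left(C_1|u_x|^2-|u|^2\right)\\
&+C_*\eps\left(W+|\nabla h_j|\right)\left(|u|^2+|\nabla u|^2\right)\Big).
\end{align*}
By (\ref{eq:small}) the two terms with $|u_x|^2$ cancel up to a small coefficient. In the first term we can replace $\partial_xh_j$ by $2C_1\kappa_jW$, again up to a small coefficient. Then we use
\begin{align*}
\int W\left(|\nabla u|^2-4|u|^2\right)&=\re\int\left(W\bar u\,(H-4)u-\bar u\,\nabla W\cdot\nabla u\right)\\
&\le\frac{C_p}L\int W\left(|u|^2+|\nabla u|^2\right)+L\int W|(H-4)u|^2 .
\end{align*}
We estimate the term with $\beta$ by (\ref{in:bump}), and all terms with small coefficients by (\ref{in:star}). The result is
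\begin{align*}
Q_j[u]\le{}&\left(-\tfrac34\kappa_j+C_p\kappa_j/L+C_*\eps\right)\int W|u|^2\\
&+C_*\int(W+W_*)|(H-4)u|^2+C_*R^{-p}\|u\|^2 .
\end{align*}

The constant $C_p$ does not depend on $L$, $t$ or $\chi$, so we may assume that $L\ge4C_p$ was chosen at the outset. The first term is then non-positive for small $\eps$. The heights $y_j$ are separated, hence the sum over $j$ of the weights $W+W_*$ is bounded by $C_*$. For small $\eps$ the second terms are therefore absorbed by (\ref{in:neg}). Finally, $mR^{-p}\le R_0^{-p}/k$, so for large $R_0$ the third terms contribute at most $\delta\|u\|^2/4$. Altogether
\[
Q[\tilde u]\le-\tfrac\delta4\|u\|^2\le-\tfrac\delta{40}\|\tilde u\|_{H^1}^2,\qquad u\in E .
\]

\emph{Step 5. The phase-space volume.} We apply Theorem \ref{thm:pert} with $\delta/40$ in place of $\delta$. Since $|G|=|\Omega|+\eps\sum_j\int_\Omega\partial_xh_j$, a change of variables gives
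\[
\pi k\le|\Omega|+\eps\sum_j\int_\Omega\big(\partial_xh_j+\eta(\varsigma-\beta+C_1\kappa_jW)\big)+C_*\eps^2m+\delta_0+Cb\ln^2(40k/\delta).
\]
Here the terms with $\varsigma$ cancel wherever $\tilde\eta=1$. By (\ref{in:dust}), the term with $\tilde\eta'$ contributes at most $C_*/R$. So the $j$-th integral does not exceed
\[
-a_j+3C_1\kappa_j\int_{\R^2}W+\frac{C_*}R=-\frac{a_j}2+\frac{C_*}R\le-\frac{\pi t^2}{16}+C_*\eps^2 .
\]
For small $\eps$ we conclude that, with $c_1=\eps t^2/8$,
\[
\pi k\ \le\ |\Omega|-c_1(m_0-8b)+\delta_0+Cb\ln^2(40k^2/\delta_0).
\]
By (\ref{in:almost}) we have $4|\Omega|\le\mu_k(b)+C\delta_0$. We choose $\delta_0$ so small that the terms proportional to $\delta_0$ add up to at most $c_1$. As $m_0\ge1$, we arrive at
\[
\mu_k(b)\ \ge\ 4\pi k+3c_1m_0-C_\alpha\,b\ln^2(k+1).
\]
Since $m_0\ge cR_0^{-6}k^{1/2-12/p}\ge cR_0^{-6}k^\alpha$, the theorem is proved. \qed

\appendix

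\section{Proof of Lemma \ref{lem:hankel} and Lemma \ref{lem:approx}}

\subsection{Proof of Lemma \ref{lem:hankel}}

We use the dyadic scheme familiar from rational approximation of functions with algebraic singularities. Move the contour in (\ref{eq:kernel}) to the two segments that join $-2$, $2i$ and $2$. With $\varphi_\xi(s)=e^{is\xi}$, the kernel becomes
\[
\frac1{2\pi}\int\sqrt{4-\xi^2}\;\varphi_\xi(s)\,\varphi_\xi(s')\,d\xi .
\]
We have $\|\varphi_\xi\|^2=(2\im\xi)^{-1}$, so the integrand defines an operator of norm at most $C(\im\xi)^{-1/2}$. The part of the contour with $\im\xi<2^{-n}$ therefore contributes at most $C2^{-n/2}$.

Divide the rest into $O(n)$ segments, each within distance $\im\xi_0/4$ of one of its points $\xi_0$. On such a segment replace $\varphi_\xi(s)$ by its Taylor polynomial of degree $n$ in $\xi-\xi_0$. Cauchy's estimate on the disc of radius $\im\xi_0/2$ shows that the error has $L^2$-norm at most $C2^{-n}\|\varphi_\xi\|$. Each segment now gives an operator of rank at most $n+1$, and the errors add up to at most $C2^{-n}$. \qed

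\subsection{Proof of Lemma \ref{lem:approx}}

Define $\xi=\xi(\zeta,\zeta')\in\R^2$ by
\[
\xi\cdot(x,y)=2\im\left((\bar\zeta-\bar\zeta')z\right).
\]
Let $U$ and $U'$ be small open arcs around $e^{-i\pi/4}$ and $e^{i\pi/4}$. Then $\xi$ is a diffeomorphism from $U\times U'$ onto a neighbourhood of $(2\sqrt2,0)$. This neighbourhood contains an open rectangle $J\times J'$ with $0\in J'$. We take for $\beta_2$ a suitable multiple of the square of a real Schwartz function with very small spectrum, so that $\operatorname{supp}\hat\beta_2\subset J'$.

Let $f\in C_0^\infty(U)$ and $g\in C_0^\infty(U')$. Then $(f,g)$ is a pair of the first kind. The functions $\tilde f(\zeta)=-\overline{g(-\zeta)}$ and $\tilde g(\zeta)=\overline{f(-\zeta)}$ form a pair of the second kind, and
\begin{align*}
f_0\overline{g_0}+\tilde f_0\overline{\tilde g_0}&=0,\\
f_1\overline{g_1}+\tilde f_1\overline{\tilde g_1}&=\iint f(\zeta)\overline{g(\zeta')}\left(\bar\zeta\zeta'-\zeta\bar\zeta'\right)e^{i\xi\cdot(x,y)}\,|d\zeta|\,|d\zeta'| .
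\end{align*}
The factor in brackets does not vanish on $U\times U'$, and finite sums of products are dense in $C_0^\infty(U\times U')$. Consequently, if $\varphi$ is a function on $\R$ with $\hat\varphi\in C_0^\infty(J)$, then $\re\varphi(x)\,\beta_2(y)$ is a limit of admissible functions in the Schwartz space.

It remains to approximate $\beta_1$ by such functions $\varphi$, uniformly with the weight $\mathsf w(x)=e^{-x_-}(1+x_+)^{2p+2}$. This suffices, because
\[
\Big(\frac1{\mathsf w(x)}+\int_x^\infty\frac{dx'}{\mathsf w(x')}\Big)\left(|\beta_2(y)|+|\beta_2'(y)|\right)\le C_p\,e^{x_-}W(x_+,y).
\]
By the Hahn--Banach theorem we have to show that a complex measure $\mu$ with $\int\mathsf w^{-1}d|\mu|<\infty$ vanishes if it annihilates all these $\varphi$. The function $\int e^{isx}d\mu(x)$ is analytic for $0<\im s<1$ and is $O((\im s)^{-2p-2})$ there. Its boundary value on the real axis, in the sense of distributions, vanishes on $J$. An analytic function of at most polynomial growth towards the real axis whose boundary value vanishes on an interval is identically zero \cite[Section 3.1]{Ho90}. Thus the finite measure $e^{-x/2}\mu$ has vanishing Fourier transform, and $\mu=0$. \qed

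\end{document}
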